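\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\HA{\mathcal H}
\newcommand\CC{\mathcal C}
\newcommand\SLR{\mathrm{SL}_2(\R)}
\newcommand\SLZ{\mathrm{SL}_2(\Z)}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\IM}{Im}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Paragraphe}{}

\begin{document}
\title{$\SLZ$-orbits of square-tiled surfaces in the strata of Abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32G15. Secondary: 30F30, 37D40}
\keywords{Square-tiled surfaces, Teichm\"uller curves, moduli space}

\begin{abstract}
The connected components of the strata were classified by Kontsevich--Zorich and by Lanneau. The discrete form of their problem asks for the $\SLZ$-orbits of square-tiled surfaces. The answer is known for $\HA(2)$ and for some Prym loci.

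We treat all components of all strata of Abelian differentials of genus $g\geq3$, apart from three components in genera three and four. Outside a finite union of proper affine invariant submanifolds, a primitive square-tiled surface is determined up to $\SLZ$ by its number of squares and by a parity invariant. In the hyperelliptic components nothing has to be removed once the number of squares is large.

The proof finds, on every such orbit, a slit torus whose area is a prime larger than the area of its complement.
\end{abstract}
\maketitle

\section{Introduction}

The moduli spaces of Abelian and quadratic differentials are stratified by the orders of the singularities, and $\SLR$ acts on each stratum. By Masur~\cite{Ma} and Veech~\cite{Ve}, the ergodic components of this action are the connected components of the strata. These were listed by Kontsevich and Zorich~\cite{KZ} and by Lanneau~\cite{La}.

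The integer points of a stratum are the square-tiled surfaces, or \emph{origamis}. They are permuted by $\SLZ$, and their orbits correspond to arithmetic Teichm\"uller curves. Hubert--Leli\`evre~\cite{HL} and McMullen~\cite{Mc} classified the orbits in $\HA(2)$, and Lanneau--Nguyen~\cite{LN} did so in Prym loci. Experiments led Zmiaikou~\cite{Zm} for $\HA(1,1)$, and Delecroix and Leli\`evre for $\HA(4)$ (see~\cite{BK}), to conjecture that two simple invariants are enough. They are the monodromy group and, when there is an involution, the position of its fixed points. To our knowledge no such classification has been published for a component of a stratum of genus at least three. Even the order of magnitude of the orbits is stated as a conjecture in~\cite[Conjecture~1.10]{JM}.

Here we prove this classification in arbitrary genus. The terms are defined in Section~\ref{sec:precise}.

\begin{Theorem}\label{main1}
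Let $\CC$ be a connected component of a stratum of Abelian differentials of genus $g\geq3$, other than $\HA^{odd}(4)$, $\HA^{odd}(2,2)$ and $\HA^{odd}(6)$. There is a finite union $\mathcal E$ of proper affine invariant submanifolds of $\CC$ with the following property. Two optimal origamis of $\CC\setminus\mathcal E$ lie in the same $\SLZ$-orbit if and only if they have the same number of squares and the same type.
\end{Theorem}

Thus a non-hyperelliptic component has, outside $\mathcal E$, at most two such orbits for each number of squares. The Prym loci show that some set $\mathcal E$ is needed in general. For hyperelliptic components it can be dropped.

\begin{Theorem}\label{main2}
Let $\CC$ be $\HA^{hyp}(2g-2)$ or $\HA^{hyp}(g-1,g-1)$, with $g\geq3$. For all sufficiently large $N$, two primitive origamis of $\CC$ with $N$ squares lie in the same $\SLZ$-orbit if and only if they have the same type.
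\end{Theorem}

\subsection{Precise formulation of the statements}\label{sec:precise}

\subsubsection{Background}
An origami is a translation surface $X$ whose relative periods lie in $\Z^2$. It covers $\R^2/\Z^2$ with degree $N=\area(X)$, and the zeroes lie over the origin. The \emph{monodromy group} of this cover is a subgroup of $S_N$. The origami is \emph{primitive} if there is no proper intermediate cover. It is \emph{optimal} if its absolute periods generate $\Z^2$. Primitive origamis are optimal.

An \emph{affine invariant submanifold} is the closure of a $\mathrm{GL}_2^+(\R)$-orbit. It is locally linear in period coordinates~\cite{EMM}.

\subsubsection{The type}
If $\CC$ is not hyperelliptic, the \emph{type} of $X$ records whether the monodromy group is contained in $A_N$.

If $\CC$ is hyperelliptic, the Weierstrass points which are not zeroes lie over the $2$-torsion points of the torus. Let $l_0$ of them lie over the origin, and $l_1,l_2,l_3$ over the other three points. The \emph{type} is $(l_0;\{l_1,l_2,l_3\})$, the triple being unordered. This is the Hubert--Leli\`evre--Kani invariant.

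In both cases the type is constant on orbits.

\begin{Remark}
Let $d=\dim_{\mathbb C}\CC$. The type depends only on the periods modulo $2$ (Lemma~\ref{monodromy}). Apply the classical count of integer points on the quadric $\{\area=N\}$ in a chart that avoids $\mathcal E$ and the loci of covers of surfaces of genus at least two. It shows that, for large $N$, every type allowed modulo $2$ is taken by $\gg N^{d-1}$ primitive origamis. Hence the orbits in Theorem~\ref{main1} have $\gg N^{d-1}$ elements, as predicted in~\cite{JM}.

In the non-hyperelliptic case both types occur. In $\HA^{hyp}(2g-2)$ the types that occur are those with
$$
l_0+l_1+l_2+l_3=2g+1,\qquad l_1\equiv l_2\equiv l_3\equiv N \pmod 2,
$$
and at most one $l_i$ equal to zero. For $g=3$ this gives four orbits for odd $N$ and three for even $N$, as Delecroix and Leli\`evre conjectured.
\end{Remark}

\subsection{Outline of the proof}

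By Eskin, Mirzakhani and Mohammadi~\cite{EMM}, it is enough to compare two sequences of orbits that equidistribute in $\CC$. Equidistribution locates an orbit only approximately, and we need exact coincidences.

\begin{Paragraphe}
Suppose that $X$ is the connected sum of a torus $T=\R^2/\Lambda$ and a surface $Y$ along a slit $v$. If the area of $T$ is a prime larger than $N/2$, then $T$ can be sheared while $Y$ stays fixed. This move connects origamis that satisfy the same congruences (Section~\ref{sec:prime}).
\end{Paragraphe}

\begin{Paragraphe}
A torus of prime area exists if $Y$ is small and $v$ crosses a cylinder of $Y$ whose period $\rho$ satisfies two conditions: $\Lambda+\Z\rho=\Z^2$, and the coordinates of $\rho$ have a small common divisor. The first condition is the difficult one. Equidistribution has no rate, so it says nothing about large primes $\ell$ dividing the index of $\Lambda+\Z\rho$.
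\end{Paragraphe}

\begin{Paragraphe}
Such a prime imposes two congruences, and we use one horocycle flow for each. Along the flow fixing $\rho$, the area of $T$ is divisible by $\ell$ with frequency $O(1/\ell)$. Along the flow fixing $v$, the vector $\rho$ lies in $\Lambda$ modulo $\ell$ with frequency $O((\log\ell)^{-\kappa})$. The product is summable over the primes (Section~\ref{sec:dyn}). The second bound rests on a Diophantine property of the periods (Section~\ref{sec:dio}).
\end{Paragraphe}

\subsection{Remarks}

The proof is not effective: it determines neither $\mathcal E$ nor the threshold in Theorem~\ref{main2}. The three components left out of Theorem~\ref{main1} are those not reached by Lemma~\ref{exists}.

Connected sums of tori and changes of splitting come from McMullen's work in genus two~\cite{Mc}. Shearing cylinders of coprime circumferences is used in~\cite{HL,Mc}. One-cylinder representatives are the main tool of~\cite{La}. The first lemma of the appendix adapts an argument of Minsky and Weiss~\cite{MW}.

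\section{Preliminaries and preparatory material}

\subsection{Periods and cylinders}

Let $\Sigma$ be the set of zeroes of $X\in\CC$, and $V=H^1(X,\Sigma;\R)$, with lattice $V_\Z$. The periods form a pair $z=(x,y)\in V^2$. The intersection form $B$ on $V$ has rank $2g$, and $\area(X)=B(x,y)$. For homology classes we write $\lambda\times\lambda'=\det(z(\lambda),z(\lambda'))$. We often use one letter for a saddle connection, its class and its period. The \emph{content} of a set of integer vectors is the greatest common divisor of their coordinates.

A cylinder has a class $\alpha\in V_\Z$, given by intersection with its core. Adding $e\in\R^2$ to the segments that cross it changes $z$ by $e\otimes\alpha$. In particular the transvection along $\alpha$ lies in the monodromy group $\Gamma\subset\mathrm{GL}(V_\Z)$ of $\CC$.

Each component contains a surface with a single horizontal cylinder~\cite{KZ}. There, each horizontal saddle connection appears on the top and on the bottom, and the parallelogram between the two copies closes up to a cylinder.

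\subsection{Surgeries}

Let $Y$ be a translation surface of genus $g-1$ with a saddle connection $v$. The ends of $v$ may coincide or be marked points. Let $T=\R^2/\Lambda$ contain an embedded segment with the same period. Cutting along the two segments and gluing crosswise gives a surface $X=T\#Y$. This \emph{splitting} persists near $X$. It gives $B$-orthogonal decompositions, defined over $\Z$,
$$
V=V_T\oplus V_Y,\qquad H_1(X)=H_1(T)\oplus H_1(Y).
$$
Here $V_T=H^1(T;\R)$, and $V_Y$ is the relative cohomology of $Y$. Put $m=\dim V_Y=d-2$.

A \emph{parallelogram} of $(Y,v)$ is a cylinder $P\subset Y$ such that $v$ runs across $P$ from one boundary to the other, and each boundary is a single saddle connection. We denote its core by $\rho$, oriented so that $\rho\times v=\area(P)>0$. Two distinct parallelograms overlap along $v$ and are not parallel. Hence their cores have non-zero intersection number.

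The subsurface $S=T\cup P$ of $X$ is a torus with two boundary components, and $H_1(S)=H_1(T)\oplus\Z\rho$. Gluing its two boundary components gives a surface $\hat S\in\HA(2)$. One subsurface $S$ has many such decompositions.

\begin{Lemma}\label{resplit}
Let $u$ be a primitive vector of $\Lambda$ with $0<u\times v<\area(T)$. Let $v'=v+k(u+\rho)$ with $k\in\Z$, and assume that $u\times v'>0$ and $\rho\times v'>0$. Then $S=T'\cup P'$, where $T'$ is a torus with slit $v'$. If $k=\pm1$ then $H_1(T)+H_1(T')=H_1(S)$.
\end{Lemma}

\begin{proof}
The slit torus is the union of a cylinder with core $u$ and a plane parallelogram with sides $u,v$. The latter and $P$ form an annulus with core $u+\rho$. Cut this annulus instead into two parallelograms with sides $u,v'$ and $\rho,v'$. The new splitting is the image of the old one under the $k$-th power of the Dehn twist in the annulus.
\end{proof}

\begin{Lemma}\label{compare}
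Let $S=T\cup P=T'\cup P'$, with slits $v,v'$. Write $v'-v=\pi+j\rho$ with $\pi\in H_1(T)$ and $j\in\Z$. If $\pi=0$, then $v'$ is parallel to $v$ or is a diagonal of $P$. If $\pi\neq0$, then $H_1(T')\neq H_1(T)$.
\end{Lemma}

\begin{proof}
Suppose that $v'$ is not parallel to $v$. Each passage of $v'$ through $T$ closes up along the slit to a class of $H_1(T)$. These classes add up to $\pi$, and their cross products with $v$ are non-zero and of one sign. So if $\pi=0$ then $v'\subset P$.

If $\pi\ne0$, then $v'$ has non-zero intersection number with some class of $H_1(T)$. It has zero intersection number with all classes of $H_1(T')$.
\end{proof}

\subsection{Monodromy}

\begin{Lemma}\label{monodromy}
Let $M$ be even, and let $z$ be the periods of an optimal origami of $\CC$.
\begin{enumerate}
\item The orbit of $z \bmod M$ under $\Gamma\times\SLZ$ depends only on $N \bmod M$ and on the type.
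\item Let $\ell\nmid M$ be prime. The orbit modulo $M\ell$ is the product of the orbit modulo $M$ with the set of all pairs modulo $\ell$ that have $B(x,y)=N$ and are independent in absolute cohomology.
\item For any splitting, the orbit modulo $M$ contains an element $\zeta$ with $\det\zeta_T$ invertible.
\end{enumerate}
\end{Lemma}

\begin{proof}
On a one-cylinder surface, the $d-1$ cylinders described above and the horizontal one give a basis of $V_\Z$. The last one meets each of the others once. By Janssen's theorem on vanishing lattices~\cite[Theorem~2.5]{Ja}, $\Gamma$ contains every automorphism of $(V_\Z,B)$ that is trivial on the radical and trivial modulo $2$.

A pair which is independent in absolute cohomology modulo each prime extends, modulo $M$, to a basis whose Gram matrix depends only on $N$. Any such extension modulo $2$ can be lifted. This proves (2), and it reduces (1) and (3) to the case $M=2$.

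Suppose that $\CC$ is hyperelliptic. Then $z\bmod2$ amounts to the list of the images of the regular Weierstrass points, and $\Gamma$ permutes these points arbitrarily. This is (1). By optimality three of them have distinct images. Moving them to the three which lie in $T$ gives (3).

Suppose that $\CC$ is not hyperelliptic. Let $q$ be the usual quadratic form on $V_\Z/2=H_1(X\setminus\Sigma;\Z/2)$, which equals $1$ on cylinder classes. Our basis is equivalent either to a tree containing $E_6$, or to a path with several leaves at one end (Brown--Humphries; see~\cite[Section~2]{Se}). In the second case its transvections would act on absolute homology modulo $2$ through $S_{2g+2}$. By~\cite{Gu} they generate there a group containing an orthogonal group of larger order. So the first case holds, and by~\cite{Ja} the group $\Gamma \bmod 2$ contains all isometries of $q$ that are trivial on the radical. By Witt's theorem, the $\Gamma$-orbit of $z \bmod 2$ is determined by $N$, $q(x)$ and $q(y)$.

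Now $y=\sum h_i\alpha_i$, summed over the horizontal cylinders with their heights. So the horizontal permutation of the squares has sign $(-1)^{N+q(y)}$, and likewise for $x$. The group $\SLZ$ permutes the three non-trivial pairs of signs. This gives (1). For (3), take $\zeta_T$ invertible. As $B$ has rank at least $4$ on $V_Y$, we can choose $\zeta_Y$ with any prescribed values of $B$ and $q$.
\end{proof}

\subsection{Equidistribution}\label{sec:equi}

Let $\CC_1\subset\CC$ be the locus of area one. An orbit $\mathcal O$ of origamis with $N$ squares gives a closed orbit $\SLR\cdot\mathcal O/\sqrt N\subset\CC_1$, with invariant probability measure $\mu$. Arithmetic quantities at the point $hX/\sqrt N$, where $h\in\SLR$, are always computed on the origami $X$.

We call a sequence of orbits of optimal origamis \emph{generic} if each proper affine invariant submanifold contains only finitely many of its terms. We use the following results of~\cite{EMi,EMM}.
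\begin{itemize}
\item Every ergodic $\SLR$-invariant probability measure is the natural measure of an affine invariant submanifold.
\item There are countably many such submanifolds.
\item A sequence of such measures that eventually leaves each proper submanifold converges to the Masur--Veech measure.
\end{itemize}

The convergence holds jointly with the periods modulo any fixed $M$. Indeed, suppose that the orbit in Lemma~\ref{monodromy}(1) is constant along a generic sequence. The pairs $(hX/\sqrt N,\,z(X)\bmod M)$ lie in a finite cover of $\CC_1$, whose components are permuted transitively by $\mathrm{SL}_2(\Z/M)$. A limit measure on this cover is absolutely continuous, and it is invariant under $\SLR$ and $\mathrm{SL}_2(\Z/M)$. The Hopf argument of Masur and Veech gives ergodicity on each component of the cover. So the limit is the uniform lift of the Masur--Veech measure.

\subsection{Two flows}\label{sec:flows}

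Consider the space of pairs $(X,T)$, where $X\in\CC_1$ and $T\subset X$ is a torus whose slit $v$ has length below a fixed bound. Lift $\mu$ to this space by counting measure on the fibres. The total mass is bounded independently of $\mu$, by the integrability estimates of Eskin and Masur~\cite{EM}. The shears $e\mapsto e+s(v\times e)v$ define a measure-preserving flow on this space, the \emph{$v$-flow}. In the same way we get the \emph{$\rho$-flow} on pairs $(X,S)$.

Let $\Omega\subset\CC_1$ be a small relatively compact chart on which $T$ and $P$ persist. It embeds in both spaces. A \emph{return} is a time at which the flow lies in this copy of $\Omega$. A set which every orbit visits with time density at most $\theta$ has measure $O(\theta)$.

\section{Representative elements}

From now on $\CC$ is as in Theorem~\ref{main1}.

\begin{Lemma}\label{exists}
Some surface of $\CC$ has a splitting with a parallelogram.
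\end{Lemma}

\begin{proof}
We use the classification of~\cite{KZ}. In a hyperelliptic component the involution preserves each of the pieces glued below.

Suppose that $\CC\subset\HA(k_1,k_2,\dots)$ has at least two zeroes. Take a one-cylinder surface $Z\in\HA(k_1+k_2-2,k_3,\dots)$ of genus $g-1$. Break up its first zero into points of orders $k_1-1$ and $k_2-1$, joined by a short horizontal $v$. The result $Y$ still has one cylinder, so it has a parallelogram. The surface $T\#Y$ lies in the stratum. When the parity of its spin structure is defined, it is opposite to that of $Z$; one sees this on a symplectic basis that avoids the slit. It lies in a hyperelliptic component exactly when $Z$ does and the stratum is $\HA(g-1,g-1)$. Varying $Z$, we get every component except $\HA^{odd}(2,2)$.

Suppose that $\CC\subset\HA(2g-2)$. Take $Z\in\HA(2g-6)$, and break up its zero into points of orders $a,b\geq0$, joined by a saddle connection $\rho$. Cut along $\rho$ and glue in a piece $S=T\cup P$. The boundary curve of $S$ has odd index, so the parity is again opposite to that of $Z$. With $Z$ hyperelliptic and $a=b$ we get the hyperelliptic component. With $g\geq4$ and $b=0$ we get the other components, except $\HA^{odd}(6)$.
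\end{proof}

\begin{Proposition}\label{model}
Let $K\geq m$. There is a surface $T\#Y\in\CC_1$ with $\area(Y)<1/20$, a class $\gamma\in H_1(Y;\Z)$, and parallelograms $P_{ik}$ \textup($1\leq i\leq K$, $0\leq k<K$\textup) with the following properties.
\begin{enumerate}
\item Any $m$ of the classes $\alpha_i$ of the cylinders $P_{i0}$ form a basis of $V_Y$.
\item The core of $P_{ik}$ is $\rho_i+kb_i\gamma$, where $b_i$ is a non-zero integer and $\rho_i\times\gamma\neq0$.
\item Each $S=T\cup P_{i0}$ has a second splitting $T'\cup P'$ with $H_1(T)+H_1(T')=H_1(S)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Start from Lemma~\ref{exists}. Rotate $v$ to the horizontal, and perturb $Y$ generically subject to $y(v)=0$. Then $v$ is the only horizontal saddle connection, so the horizontal flow of $Y$ is minimal. Its first return map to a transversal is an interval exchange whose lengths are linear coordinates on $\{y(v)=0\}$. By~\cite{Ma,Ve} we may assume that it is uniquely ergodic.

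By Poincar\'e recurrence for the $v$-flow, $(Y,v)$ has infinitely many parallelograms, with directions tending to the horizontal. By unique ergodicity their classes $\alpha$ tend projectively to $y_Y$. The only proper rational subspace containing $y_Y$ is the annihilator of $v$, and $\alpha(v)=\pm1$. So these classes eventually leave every proper rational subspace, and we can choose $K$ of them that satisfy (1).

Close up a long horizontal segment along a short transversal, to get a simple closed curve $\gamma$ disjoint from $v$. Its normalized class is close to $y_Y$. Replace $y_Y$ by this class. The parallelograms persist, and $Y$ now has a single horizontal cylinder, with core $\gamma$. The affine Dehn twist in this cylinder fixes $v$. Its powers carry $P_{i0}$ to parallelograms $P_{ik}$ as in (2).

Finally take $T$ large and perturb the whole surface generically. The region
$$
\{u:\ |u\times v|\leq\area(T),\ |u\times\rho_i|\leq\rho_i\times v\}
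$$
has area $4\area(T)$. By Minkowski's theorem it contains a primitive $u\in\Lambda$. By genericity the inequalities are strict, and we may take $u\times v>0$. Lemma~\ref{resplit} applies with $k=1$ or $k=-1$, and gives (3).
\end{proof}

We use Linnik's theorem in the following form~\cite{Ga,TZ}. There is $\delta_0>0$ such that, for large $t$, all $q\leq t^{\delta_0}$ and all $a$ prime to $q$,
\begin{equation}\label{linnik}
\#\{p\in[0.99\,t,\,t):\ p\equiv a\bmod q\}\geq \frac{t}{(q\log t)^2}.
\end{equation}
Fix $\delta=\delta_0/5$ and $K$ with $(m+1)/K<\delta/2$. Fix also a small connected chart $\Omega\subset\CC_1$ on which the conclusions of Proposition~\ref{model} hold. Implied constants may depend on these choices.

\section{Tori of prime area}\label{sec:prime}

In this section $N$ is large, $X=T\#Y$ is an origami with $N$ squares and $\area(Y)\leq N/20$, and $n=\area(T)$ is odd. We call a parallelogram \emph{admissible} if its period $\rho$ has content at most $N^\delta$ and $\Lambda+\Z\rho=\Z^2$.

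\subsection{Changing one parallelogram}

\begin{Lemma}\label{free}
Let $T'\#Y'$ be an origami in which $\area(T')$ is a prime $p>\area(Y')$. Then its orbit depends only on $p$ and on $Y'$ with its slit.
\end{Lemma}

\begin{proof}
Make the slit horizontal. It is embedded in $T'$, so the lattice of $T'$ is one of the $p$ sublattices of index $p$ that do not contain $(1,0)$. Let $t$ be the least common multiple of the circumferences of the horizontal cylinders of $Y'$. They are all smaller than $p$, so $p\nmid t$. The matrix $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ fixes $Y'$ with its slit, and permutes the $p$ lattices cyclically.
\end{proof}

\begin{Proposition}\label{basic}
If $P$ is admissible, the orbit of $X$ depends only on $N$, on $Y\setminus P$, and on the vector $v$ modulo $2$.
\end{Proposition}

\begin{proof}
Apply $\SLZ$ so that $\rho=(r,0)$. The area $A=n+\rho\times v$ of $S$ is prime to $r$. Call an integer $y$ \emph{good} if $0<ry\leq N/20$ and $A-ry$ is prime. Good integers exist by~\eqref{linnik}.

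\emph{Step 1: $S$ contains a torus of prime area.}
The heights of the closed curves of $S$ generate $\Z$. Suppose that $\hat S$ had two horizontal cylinders, of heights $h_1,h_2$. The saddle connection $\rho$ is invariant under the involution, so it would be the one that appears on both sides of the long cylinder. All those heights would then be multiples of $h_1+h_2$, which is impossible. So $\hat S$ has one horizontal cylinder, of height one. Its saddle connections have lengths $r,\lambda_1,\lambda_2$.

Remove the parallelogram between the two copies of $\rho$. What remains is a torus with a slit $v_0$ of height one. For a suitable labelling, its lattice has the basis $v_0+(\lambda_1,0)$, $-v_0+(\lambda_2,0)$. One of these two vectors, $u$, satisfies $u\times v_0\geq(A-r)/2$. It has height $\pm1$, so $|u\times\rho|=r$. Lemma~\ref{resplit} now gives splittings of $S$ whose slits have any height from $1$ to $A/(3r)$. Choose one whose slit $v'$ has good height.

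If $r$ is odd, then $v'\equiv v \bmod 2$. To see this, consider the four regular Weierstrass points of $\hat S$ other than the midpoint of $\rho$, and double their positions. The three in $T$ give the three classes modulo $2$ different from $v$, because $n$ is odd. The centre of $P$ gives $v+\rho$. So $v$ is the only class that is missed, and the same holds for $v'$.

\emph{Step 2: moving the slit.}
For good $y$ and $x\in\Z$, let $\Phi(x,y)$ be the orbit obtained from $Y\setminus P$ with the slit $(x,y)$. It is well defined by Lemma~\ref{free}. Let $y'=y+k$ also be good. Choose an integer $a$ with $N/5<ay-x\leq N/4$, and choose the lattice of the torus so that it contains $u=(a,1)$. Lemma~\ref{resplit} gives
\begin{equation}\label{move}
\Phi(x,y)=\Phi(x+k(a+r),\,y').
\end{equation}
Go back from $y'$ to $y$ with the vector $(a+1,1)$ in place of $u$. All the cross products of these two vectors with the slits lie between $N/10$ and $N/2$, so the lemma applies again. We get $\Phi(x,y)=\Phi(x-k,y)$. Hence $\Phi(\cdot,y)$ has period $G$, the greatest common divisor of the differences of good integers.

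By~\eqref{linnik} there are at least $N^{1-3\delta}$ good integers, so $Gr\leq N^{3\delta}$. Applied to the modulus $Gr$, the bound~\eqref{linnik} then shows that only one invertible class modulo $Gr$ reduces to $A$ modulo $r$. Therefore either $G=1$, or $G=2$ and $r$ is odd. By~\eqref{move}, $\Phi$ is constant in the first case, and it depends only on $(x,y)\bmod 2$ in the second. Together with Step~1 this proves the proposition.
\end{proof}

\subsection{Changing the whole complement}

\begin{Proposition}\label{connect}
Let $M$ be sufficiently divisible, let $\mathcal G\subset\SLR$ be compact, and let $N$ be large. Consider two origamis in $\sqrt N\,\mathcal G\,\Omega$, marked by the chart. Assume that they have the same periods modulo $M$, that $n$ is prime to $M$, and that on each of them some $P_{ik}$ is admissible. Then they lie in the same orbit.
\end{Proposition}

\begin{proof}
Let $M_1$ be divisible by all primes up to a large bound, and by the intersection numbers of the distinct cores of the $P_{ik}$. Take for $M$ a multiple of $M_1$ such that $MV_{Y,\Z}\subset M_1\sum_{i\leq m}\Z\alpha_i$. The periods of the two surfaces $Y$ then have the form
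$$
\xi_0+M_1\sum_{i=1}^m e_i\otimes\alpha_i,\qquad e_i\in\Z^2,
$$
with the same $\xi_0$. Join the two origamis by a path in $\sqrt N\,\SLR\,\Omega$ of length $O(\sqrt N)$. Cover the corresponding path of surfaces $Y$ by a bounded number of small \emph{boxes}. A box is a product of squares of side $\asymp\sqrt N$ in the variables $e_i$, and consecutive boxes share half of their points.

At every integer point of a box, $n=N-\area(Y)$ is prime to $M_1$. Call a parallelogram \emph{usable} at such a point if the content of its period is at most $N^\delta$ and is prime to $n$.

Suppose that two parallelograms, with periods $\rho$ and $\rho'$, are usable. For each prime $\ell\mid n$, choose a line modulo $\ell$ that avoids $\rho$, $\rho'$ and the primitive vector along $v$. This is possible since $\ell\geq3$. Let $\Lambda$ be a lattice with $\Z^2/\Lambda\simeq\Z/n$ that reduces to these lines. Then $v$ embeds in $\R^2/\Lambda$, and both parallelograms are admissible. By Proposition~\ref{basic}, a point with a usable parallelogram therefore determines an orbit, and this orbit does not depend on the parallelogram.

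Let $P$ be usable, with class $\alpha$, and add $M_1e\otimes\alpha$ to the periods. This keeps $Y\setminus P$ and $v\bmod2$ fixed, so $P$ stays usable and the orbit is unchanged. The period $\rho'$ of any other parallelogram changes by $M_1\alpha(\rho')e$, with $\alpha(\rho')\ne0$. Let $e$ range over a square of side $\asymp\sqrt N$. Then $\rho'$ is divisible by some prime $\ell\nmid M_1$ for a proportion at most $\sum_{\ell\nmid M_1}\ell^{-2}+o(1)$ of the choices. Its content exceeds $N^\delta$ for a proportion $o(1)$. So all of $P_{10},\dots,P_{m0}$ are usable after the move, with probability at least $1-1/(100m)$.

Apply this first to the given admissible parallelograms, with $e$ restricted to a fixed sublattice so that the periods keep the form above. (We take $M_1$ divisible by the index of that sublattice.) We reach points at which $P_{10},\dots,P_{m0}$ are all usable.

From such a point, resample $e_1,\dots,e_m$ one after another inside a box. The final point is uniformly distributed in the box. Hence $99\%$ of the points of the box have all $m$ parallelograms usable and give the orbit we started from. Consecutive boxes overlap, so this orbit is the same along the whole chain.
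\end{proof}

\section{A Diophantine property of the periods}\label{sec:dio}

In this section and the next we fix a generic sequence of orbits. All limits are taken along it.

For $X\in\CC_1$, let $\psi$ be the linear form on $E=\bigwedge^2H_1(X,\Sigma;\R)$ given by $\psi(\lambda\wedge\lambda')=\lambda\times\lambda'$. It is invariant under $\SLR$. We give $E$ the continuous norm induced by that of~\cite{AGY}. A bounded element of $\SLR$ distorts this norm by a bounded factor.

\begin{Proposition}\label{dio}
There are $A,\eta>0$ with the following property. For each $\varepsilon>0$ there is $c>0$ such that, for all late terms of the sequence, the set $\Omega'$ of points of $\Omega$ satisfying
\begin{equation}\label{eq:dio}
|\psi(\beta)|\geq c\,\|\beta\|^{-A}\quad\text{for all integer $\beta\in E$ with }0<\|\beta\|\leq N^\eta
\end{equation}
has $\mu(\Omega\setminus\Omega')\leq\varepsilon$.
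\end{Proposition}

\subsection{A local spectral gap}

Let $G_X$ be the group of automorphisms of $(V,B)$ that are trivial on the radical and preserve the plane spanned by $x,y$. It is an extension of $\mathrm{SL}_2\times\mathrm{Sp}_{2g-2}$ by a vector group. It is perfect and generated by unipotent elements. By Eskin, Filip and Wright~\cite{EFW}, it is the identity component of the algebraic hull of the Kontsevich--Zorich cocycle over $\CC_1$.

Let $\Xi$ be the space of pairs $(X,W)$, where $W\subset E$ is a rational subspace that is not $G_X$-invariant. We give it the product of $\mu$ and counting measure. Let $\mathsf P$ be the operator on $L^2(\Xi)$ that averages over a fixed symmetric, continuous, compactly supported probability density on $\SLR$, positive at the identity.

\begin{Lemma}\label{gap}
There is a finite union $\mathcal B$ of proper affine invariant submanifolds with the following property. For each compact $\mathcal K\subset\CC_1\setminus\mathcal B$ there is $\theta>0$, independent of $\mu$, such that $\|\mathsf Pw\|\leq1$. Here $w$ is multiplication by $e^{\theta}$ over $\mathcal K$ and by $e^{-\theta}$ elsewhere.
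\end{Lemma}

\begin{proof}
Let $F$ be the quotient of the exterior algebra of $E$ by its $G_X$-fixed vectors. As $G_X$ is perfect, it fixes no non-zero vector of $F$. Pl\"ucker coordinates give an equivariant map from $\Xi$ to the bundle $\mathbb P(F)$.

A probability measure on a projective space that is invariant under a unipotent one-parameter group is supported on the fixed vectors. So $G_X$ preserves no probability measure on a fibre of $\mathbb P(F)$. By Zimmer's cocycle reduction~\cite{Zi}, the Masur--Veech measure has no $\SLR$-invariant lift to $\mathbb P(F)$. The fibres are compact, so the existence of an invariant lift passes to limits. By Section~\ref{sec:equi}, all ergodic measures that do lift are supported in one finite union $\mathcal B$.

We claim that there is $\theta>0$ such that $\|\mathsf Pf\|\leq e^{-\theta}\|f\|$ whenever at least half of the mass of $|f|^2$ lies over $\mathcal K$. Otherwise there are asymptotically invariant unit vectors $f$ with this property. Push the measures $|f|^2$ forward to $\mathbb P(F)$ and take a weak limit. It is finite and invariant, and it has mass at least $1/2$ over $\mathcal K$. This contradicts the choice of $\mathcal B$.

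Now let $f$ be arbitrary. If half of the mass of $|wf|^2$ lies over $\mathcal K$, the claim gives $\|\mathsf Pwf\|\leq\|f\|$. If not, then already $\|wf\|\leq\|f\|$.
\end{proof}

\subsection{Approximate relations}

Let $D=\dim E$.

\begin{Lemma}\label{notinv}
If $A$ is large and $\eta$ is small, the following holds for all large $H\leq 2N^\eta$ and all $X\in\Omega$ in the support of $\mu$. Let $W\neq0$ be spanned by integer vectors $\beta$ with $\|\beta\|\leq H^{D}$ and $|\psi(\beta)|\leq H^{-A}$. Then $W$ is not $G_X$-invariant.
\end{Lemma}

\begin{proof}
Below, the exponents $O(1)$ do not depend on $A$. Suppose that $W$ is invariant. The unipotent radical of $G_X$ has a non-zero fixed vector in $W$, and its fixed space in $E$ is $\bigwedge^2H_1(X)$. So $W'=W\cap\bigwedge^2H_1(X)$ is a non-zero invariant rational subspace of height $H^{O(1)}$.

Let $\Theta\subset H_1(X)$ be the plane dual to $x,y$. The stabilizer of $W'$ in $\mathfrak{sp}(H_1(X))$ contains the maximal subalgebra $\mathfrak{sl}(\Theta)\oplus\mathfrak{sp}(\Theta^\perp)$. There are two cases.

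Suppose that the stabilizer equals this subalgebra. Its centralizer then contains a non-scalar integer matrix of norm $H^{O(1)}$, and $\Theta$ is an eigenspace of this matrix. So $\Theta$ has height $H^{O(1)}$. But the origami is optimal, so the integer lattice of $\Theta$ has a basis with intersection number $N$. This is impossible for small $\eta$.

Otherwise $W'$ is invariant under the whole symplectic group. It then contains the symplectic bivector or the whole primitive part of $\bigwedge^2H_1(X)$. In both cases it contains a bounded integer vector $\beta$ with $|\psi(\beta)|\gg1$. But $\beta$ is a combination of the generators of $W$ with coefficients $H^{O(1)}$. This is impossible for large $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dio}]
Choose $\mathcal K$ as in Lemma~\ref{gap}, with $\mu(\mathcal K)\geq1-\varepsilon/8$ for late terms. Run the random walk $X_0,X_1,\dots$ defined by $\mathsf P$, with $X_0$ distributed according to $\mu$. Call a path \emph{regular} if, for every $k$, at least $3k/4$ of the points $X_1,\dots,X_k$ lie in $\mathcal K$. By the maximal inequality, a path is regular with probability at least $1-\varepsilon/2$.

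Fix a large $H\leq2N^\eta$. Let $W(X,R)$ be the span of the integer vectors with $\|\beta\|_X\leq R$ and $|\psi(\beta)|\leq H^{-A}$. These spaces increase with $R$. So the set $\Xi_1$ of elements of $\Xi$ of the form $(X,W(X,R))$ has measure at most $D$.

Let $Z_H$ be the set of $X\in\Omega$ with $W(X,H)\neq0$. For such $X$ there is a least $j\in\{1,\dots,D\}$ with $W(X,H^j)=W(X,H^{j+1})$. Call this space $W$. By Lemma~\ref{notinv}, the pairs $(X,W)$ form a subset $\Xi_0$ of $\Xi$, of measure at most one.

Choose $k\asymp\log H$ so that $k$ steps of the walk distort norms by at most $H^{1/2}$. Then $W=W(X_k,H^{j+1/2})$, so every path that starts in $\Xi_0$ is in $\Xi_1$ at time $k$. On a regular path, the product of the $k$ weights $w$ is at least $e^{\theta k/2}$. The probability that a path starts in $Z_H$ and is regular is therefore at most
$$
e^{-\theta k/2}\,\langle 1_{\Xi_0},(\mathsf Pw)^k1_{\Xi_1}\rangle\leq\sqrt D\,e^{-\theta k/2}.
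$$
This is a negative power of $H$. Sum it over the powers of two between a large $H_0$ and $2N^\eta$. The union of the sets $Z_H$ then has measure at most $\varepsilon$. Outside this union, \eqref{eq:dio} holds with $c=(2H_0)^{-A}$.
\end{proof}

\section{Dynamics along the slits versus arithmetic of the periods}\label{sec:dyn}

Let $(T,P)$ be any one of the finitely many pairs in Proposition~\ref{model}, including the pairs $(T',P')$ of item (3). Fix $\varepsilon>0$, and let $\Omega'$ be given by Proposition~\ref{dio}.

\subsection{The area of the torus along the $\rho$-flow}

For a prime $\ell$, consider the points of $\Omega$ at which the image of $\Lambda$ in $(\Z/\ell)^2$ is a line. Let $D_\ell$ be the set of those at which this line contains $\rho$. Let $F_\ell$ be the set of those in $\Omega'$ at which it does not.

\begin{Lemma}\label{sieve}
If $\ell\leq N^{\eta/2}$ then $\mu(F_\ell)=O(1/\ell)$.
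\end{Lemma}

\begin{proof}
Consider an orbit of the $\rho$-flow that meets $F_\ell$. The cross products of $\rho$ with the classes of $H_1(S;\Z)$ form a group $\Delta\Z$, which is constant along the orbit. We have $\ell\nmid\Delta$.

At a return, let $u_1,u_2$ be the basis of $H_1(T)$ given by the chart. The class
$$
\pi_0=\big((\rho\times u_2)\,u_1-(\rho\times u_1)\,u_2\big)/\Delta
$$
is primitive, has norm $\asymp N/\Delta$, and satisfies $\psi(\rho\wedge\pi_0)=0$. Since the orbit meets $\Omega'$, we get $N/\Delta\gg N^\eta$.

Compare two returns $s,s'$, with slits $v,v'$, and write $v'-v=\pi+j\rho$ as in Lemma~\ref{compare}. The areas of the two tori differ by $\rho\times\pi\in\Delta\Z$. Suppose that they are equal, so that $\pi\in\Z\pi_0$. If $\pi=0$, then $|s-s'|=O(1)$ by Lemma~\ref{compare}. If $\pi\neq0$, then at time $s$ the class $v'$ has norm $\gg N/\Delta$, while its length is $O(1+|s-s'|)$. So $|s-s'|\gg N/\Delta$.

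Thus each value of the area is taken with time density $O(\Delta/N)$. At most $N/(\Delta\ell)+1$ of the possible values are divisible by $\ell$. So $F_\ell$ is visited with density $O(1/\ell+\Delta/N)=O(1/\ell)$.
\end{proof}

\subsection{The parallelograms along the $v$-flow}

Each return $s$ of the $v$-flow gives a parallelogram of the same pair $(Y,v)$. We denote its core by $\rho_s\in H_1(Y;\Z)$. At time zero it has norm $O(1+|s|)$.

\begin{Lemma}\label{deviation}
There is $C_1\geq 1$ with the following property. Let $X\in\Omega'$, let $H$ be large in terms of $\varepsilon$, and suppose that $L=\exp((\log H)^{C_1})$ is at most $N^{\eta/2}$. Let $\phi\in H^1(Y;\Z)$ be non-zero, of norm at most $H$. Then the returns $s\in[0,L]$ with $\phi(\rho_s)=0$ have measure at most $L/\log H$.
\end{Lemma}

\begin{proof}
Normalize $Y$ to have area one and $v$ to be horizontal. Write $a_\tau=\mathrm{diag}(e^\tau,e^{-\tau})$ and $h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. Up to a bounded rescaling of time, the $v$-flow is $h_s$.

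Let $\phi^\vee$ be the class dual to $\phi$. If it is a multiple of $v$, then $\phi(\rho_s)$ is never zero, because $\rho_s$ crosses $v$ once. So assume that it is not. Write $\phi=ax+by+\phi^0$, with $\phi^0$ orthogonal to $x$ and $y$. Then $|b|+\|\phi^0\|\ll H$, and~\eqref{eq:dio} gives
$$
|a|\asymp|v\times\phi^\vee|\gg H^{-A}.
$$

Let $c_2,C_2$ be the constants of Lemmas~\ref{nondiv} and~\ref{hodge}. Put
$$
\epsilon=(\log H)^{-2/c_2},\qquad t=\epsilon^{-C_2}(\log H)^2,
$$
and choose $C_1$ so that $L\geq e^{(A+3)t}$.

Let $\sigma\neq v$ be a saddle connection of $Y$. Its class is not a multiple of $v$. Indeed, if it were $kv$, then $\sigma$ would cross $P$ exactly $|k|$ times, parallel to $v$. These crossings would use up its whole length, and $\sigma$ would be $v$. So if $\sigma$ has length at most $e^t$, then~\eqref{eq:dio} gives $|y(\sigma)|\gg e^{-At}$.

It follows that, for each $\tau\in[0,t]$, every $\sigma\ne v$ has length at least one on $a_{-\tau}h_sY$ for $s=0$ or for $s=L$. Apply Lemma~\ref{nondiv} for each $\tau$, and then Markov's inequality. Outside a set of $s\in[0,L]$ of measure $O(L/(\log H)^2)$, we have $s\geq e^{2t}$, and for at least half of the $\tau\in[0,t]$ all saddle connections $\sigma\neq v$ have length at least $\epsilon$ on $a_{-\tau}h_sY$.

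For such an $s$, write $h_s=a_{\tau_0}h_1a_{-\tau_0}$ with $e^{2\tau_0}=s$. Along $a_\tau$, the logarithm of the Hodge norm changes at rate at most one. On half of the last $t$ units of time, Lemma~\ref{hodge} improves this rate for $\phi^0$. So on $h_sY$ the norm of $\phi^0$ is $O(Hs\,e^{-c(\log H)^2})$, for some $c>0$.

If $s$ is a return, then $\rho_s$ has bounded norm on $h_sY$. Moreover $|y(\rho_s)|\asymp1$ and $x(\rho_s)=-s\,y(\rho_s)+O(1)$. Hence, for some $c'>0$,
$$
|\phi(\rho_s)|\geq c'sH^{-A}-O(H)-O\big(Hs\,e^{-c(\log H)^2}\big)>0. \qedhere
$$
\end{proof}

\subsection{Large primes}

\begin{Proposition}\label{tight}
We have $\displaystyle\lim_{Q\to\infty}\ \limsup\ \mu\Big(\bigcup_{\ell>Q}D_\ell\Big)=0$.
\end{Proposition}

\begin{proof}
Let $X\in D_\ell\cap\Omega'$, with $\ell$ large. Note that $\ell\leq N$. The classes of $H_1(Y;\Z)$ whose period lies in $\Lambda+\ell\Z^2$ form a subgroup of index $\ell$, because the origami is optimal. A return $s$ of the $v$-flow lies in $D_\ell$ exactly when $\rho_s$ belongs to this subgroup.

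Define scales by
$$
\log H_0=(\log\ell)^\kappa,\qquad L_j=\exp((\log H_j)^{C_1}),\qquad H_{j+1}=L_j^{2g}.
$$
Choose the constant $\kappa>0$ so small that $H_{2g}<\ell^{\eta/2}$.

Let $E_j$ be the real span of the classes $\rho_s$, over the returns $s\in[0,L_j]$ that lie in $D_\ell$. For $j\leq2g-2$, the determinant of any $2g-2$ of these classes is divisible by $\ell$ and smaller than $\ell$ in absolute value. So $E_j$ is a proper subspace of $H_1(Y;\R)$. Hence $E_j=E_{j+1}$ for some $j<2g-2$.

Some non-zero integer class $\phi$ of norm at most $H_{j+1}$ vanishes on $E_j$, and therefore on $E_{j+1}$. By Lemma~\ref{deviation}, with $L=L_{j+1}$,
\begin{equation}\label{sparse}
\text{the orbit of $X$ spends time at most $L(\log\ell)^{-\kappa}$ in $D_\ell$ during }[0,L].
\end{equation}

Let $\Omega''$ be the set of points of $\Omega'$ whose orbit spends time at least $c_0L$ in $\Omega'$ during $[0,L]$, for every $L>0$. By the maximal ergodic theorem, $\mu(\Omega'\setminus\Omega'')=O(c_0)$. Choose $c_0$ so that this is at most $\varepsilon$.

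Let $X\in D_\ell\cap\Omega''$. The lattice $\Lambda$ is constant along the orbit, so every return to $\Omega'$ lies in $D_\ell$ or in $F_\ell$. By~\eqref{sparse}, the function
$$
1_{F_\ell}-\tfrac12c_0(\log\ell)^\kappa\,1_{D_\ell}
$$
has positive integral over some initial segment of the orbit of $X$. The maximal ergodic theorem now gives
$$
\mu(D_\ell\cap\Omega'')\leq 2c_0^{-1}(\log\ell)^{-\kappa}\,\mu(F_\ell).
$$

A point lies in $F_\ell$ for at most $2/\eta$ primes $\ell>N^{\eta/2}$, since all of them divide $\area(T)$. For the other primes we use Lemma~\ref{sieve}. Thus
$$
\mu\Big(\bigcup_{\ell>Q}D_\ell\Big)\leq2\varepsilon+O(c_0^{-1})\Big(\sum_{\ell>Q}\frac1{\ell(\log\ell)^\kappa}+\frac1{(\log N)^\kappa}\Big).
$$
The series over the primes converges, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Parallelograms of small content}

\begin{Proposition}\label{content}
Outside a subset of $\Omega$ whose measure tends to zero, some $P_{ik}$ has a period of content at most $N^\delta$.
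\end{Proposition}

\begin{proof}
Let $e$ be the content of $z(H_1(Y;\Z))$. We first show that $e\leq N^{\delta/2}$ outside a set of measure $o(1)$.

Use the $\rho$-flow for $S=T\cup P_{10}$. At every return, $e$ divides the content of $\rho_1$, which is constant and is $O(N)$. Fix a large $L$. Take two returns whose distance lies between a suitable constant $C$ and $L$. By Lemma~\ref{compare} their subspaces $H_1(T)$ differ. So their two groups $H_1(Y)$ generate a subgroup of corank at most one in $H_1(X)$, of index $O_L(1)$ in its saturation. As the origami is optimal, the two values of $e$ have greatest common divisor $O_L(1)$.

Hence, for large $N$, an interval of length $L$ contains $O(1/\delta)$ returns that are $C$-separated and have $e>N^{\delta/2}$. So the set where $e>N^{\delta/2}$ has measure $O(1/L)$, and $L$ is arbitrary.

Now let $e_i$ be the content of the pair $\{\rho_i,\gamma\}$. Any $m$ of the $\rho_i$ span $H_1(Y;\R)$, so any $m$ of the integers $e_i/e$ have bounded greatest common divisor. All of them divide the content of $\gamma$, which is $O(N)$. Hence $\prod_i(e_i/e)\ll N^m$, and $e_i\ll eN^{m/K}$ for some $i$.

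For this $i$, let $r_k$ be the content of $\rho_i+kb_i\gamma$. The integers $r_k/e_i$ have bounded pairwise common divisors. They all divide $b_i\,\rho_i\times\gamma$, which is non-zero and is $O(N)$. So $r_k\ll e_iN^{1/K}$ for some $k$. Our choice of $K$ gives $r_k\leq N^\delta$.
\end{proof}

\section{Proof of Theorem~\ref{main1} and Theorem~\ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main1}]
Suppose that no $\mathcal E$ works. There are countably many affine invariant submanifolds, so we get two generic sequences of orbits $\mathcal O\neq\mathcal O'$ which have, term by term, the same $N$ and the same type. Passing to a subsequence, we may assume that the type is constant and that $N$ is eventually constant modulo every integer.

Let $M$ be as in Proposition~\ref{connect}, and divisible by all primes up to a large bound. By Lemma~\ref{monodromy}, the two sequences give the same orbit modulo $M$, and this orbit contains a class $\zeta$ with $\det\zeta_T$ invertible. Consider the event that $hX/\sqrt N\in\Omega$ and $z(X)\equiv\zeta \bmod M$. By Section~\ref{sec:equi}, its probability tends to some $p_0>0$ along each sequence.

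Call a prime \emph{bad} if it divides the index of $\Lambda+\Z\rho$ in $\Z^2$ for some $P_{ik}$. We treat large and small primes separately.

Let $\ell$ be bad. If $\Lambda$ has rank one modulo $\ell$, the point lies in the set $D_\ell$ of some pair $(T,P_{ik})$. Suppose that $\Lambda$ has rank zero and that $\ell$ is large. By optimality some $\rho_i$ is non-zero modulo $\ell$. The periods of $S=T\cup P_{i0}$ then span a line. By Proposition~\ref{model}(3), the periods of $T'$ span the same line, so the point lies in the set $D_\ell$ of $(T',P')$. By Proposition~\ref{tight}, we can therefore choose $Q$ such that a bad prime $\ell>Q$ occurs with limiting probability less than $p_0/8$.

In our event no prime dividing $M$ is bad, since $\det\zeta_T$ is invertible. Let $\ell\leq Q$ with $\ell\nmid M$. By Lemma~\ref{monodromy}(2), in the limit $z\bmod\ell$ is uniformly distributed among the $\asymp\ell^{2d-1}$ independent pairs with $B=N$. The restriction of $z$ to the three-dimensional space $H_1(S)$ can have rank at most one in $O(\ell^4)$ ways. Each of them has $O(\ell^{2d-7})$ extensions with $B=N$, because $B$ has rank $2g-4>0$ on the annihilator of $H_1(S)$. So $\ell$ is bad with conditional probability $O(\ell^{-2})$. By the choice of $M$, these probabilities add up to less than $1/2$.

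By Proposition~\ref{content}, we lose probability $o(1)$ by asking for a parallelogram of content at most $N^\delta$. We lose less than $p_0/8$ by asking that $h$ lie in a fixed compact subset of a fundamental domain for the level $M$ subgroup of $\SLZ$.

So, for late terms, both $\mathcal O$ and $\mathcal O'$ contain origamis with periods $\zeta$ modulo $M$ that satisfy the hypotheses of Proposition~\ref{connect}. Hence $\mathcal O=\mathcal O'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Apisa~\cite{Ap1,Ap2}, a proper affine invariant submanifold of $\CC$ is a closed orbit or a locus of branched covers, of fixed degree, of surfaces of lower genus.

A closed orbit contains optimal origamis for at most one $N$. An optimal origami that covers a torus with degree $k$ has $N\leq k$. Suppose that an origami covers, with degree greater than one, a surface $X'$ of genus at least two. The periods of $X'$ are relative periods of the origami, so $X'$ is an intermediate cover, and the origami is not primitive.

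Thus $\mathcal E$ contains only finitely many primitive origamis, and Theorem~\ref{main1} applies to all the others.
\end{proof}

\appendix
\section{Surfaces with a short horizontal saddle connection}

Here $Y$ has area one and lies in a fixed stratum, and $v$ is a horizontal saddle connection of $Y$. It may be closed and arbitrarily short. Its period is non-zero, so it does not separate $Y$. We need two standard estimates in a form that ignores $v$.

\begin{Lemma}\label{nondiv}
Let $I$ be an interval such that each saddle connection $\sigma\neq v$ has length at least one on $h_sY$ for some $s\in I$. Then the set of $s\in I$ at which some $\sigma\neq v$ is shorter than $\epsilon$ has measure $O(\epsilon^{c_2}|I|)$. The constant $c_2>0$ depends only on the stratum.
\end{Lemma}

\begin{proof}
We follow~\cite[Section~6]{MW}. Let $J$ be the largest number of pairwise non-crossing saddle connections. Put $c_2=1/(2J+2)$ and $\epsilon_j=\epsilon^{1-jc_2}$.

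Consider a time at which some $\sigma\neq v$ is shorter than $\epsilon$. There is $j\leq J$ such that the largest non-crossing families with lengths at most $\epsilon_j$, and with lengths at most $\epsilon_{j+1}$, have the same size. Take such a family at level $\epsilon_j$, different from $\{v\}$, and fill in the triangles that it bounds. The resulting complex has small area, so it is not the whole surface. Since $v$ does not separate, its boundary contains an edge $\sigma\neq v$.

A saddle connection of length $l$ that crosses $\sigma$ lets us enlarge the family by one of length $O(\epsilon_j+l)$; this is the usual extension lemma for complexes~\cite{MW}. So every saddle connection crossing $\sigma$ has length at least $\vartheta=\epsilon_{j+1}/C$. We say that $\sigma$ is \emph{isolated} at this time.

Fix $j$. For each $\sigma$ that is isolated at some time $s_\sigma$, let $I_\sigma\subset I$ be the interval on which it is shorter than $\vartheta$. If $s\in I_\sigma\cap I_{\sigma'}$ and $s_\sigma\leq s_{\sigma'}\leq s$, then $s_{\sigma'}\in I_\sigma$, so $\sigma$ and $\sigma'$ do not cross. The same holds to the right of $s$. Hence the intervals $I_\sigma$ cover each point at most $2J$ times.

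The period of $\sigma$ is affine in $s$, and its length reaches $\vartheta$ on $I$. So $\sigma$ has length at most $\epsilon_j$ on a fraction $O(\epsilon_j/\vartheta)=O(\epsilon^{c_2})$ of $I_\sigma$. It remains to sum over $\sigma$ and $j$.
\end{proof}

\begin{Lemma}\label{hodge}
Suppose that all saddle connections other than $v$ have length at least $\epsilon$, where $\epsilon$ is small. Let $\phi^0\in H^1(Y;\R)$ be non-zero and orthogonal to $x,y$. Then the logarithmic derivative of its Hodge norm along $a_\tau$ is at most $1-\epsilon^{C_2}$. The constant $C_2$ depends only on the stratum.
\end{Lemma}

\begin{proof}
Write $\phi^0$ as the real part of a holomorphic form $f\omega$, where $\omega$ is the differential of $Y$. The function $f$ is holomorphic away from the singularities, square integrable, and of mean zero. By Forni's variational formula~\cite{Fo}, the derivative is at most $|\int f^2|/\|f\|^2$. Multiply $f$ by a constant of modulus one so that $\int f^2\geq0$. Then $\int f^2=\|f\|^2-2\|\IM f\|^2$. So it is enough to prove that $\|f\|\leq\epsilon^{-O(1)}\|\IM f\|$.

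On a plane disc or half-disc, the inequality of Friedrichs~\cite{Fr} bounds the $L^2$ distance from a holomorphic $f$ to the constants by $O(\|\IM f\|)$.

At each singularity take the open half-discs of radius $\epsilon/10$ with horizontal diameter. They contain no singularity, because $v$ is horizontal. Add discs of radius $\epsilon/100$, centred on an $(\epsilon/1000)$-net in the set of points at distance at least $\epsilon/50$ from the singularities. These $O(\epsilon^{-2})$ sets cover $Y$ up to a null set.

Join two of these sets when they overlap in area $\gg\epsilon^2$. The resulting graph is connected, because $v$ does not separate. Comparing the constants along paths in this graph, we find that $f$ is within $\epsilon^{-O(1)}\|\IM f\|$ of a single constant. Since $f$ has mean zero, the estimate follows.
\end{proof}

\end{document}
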